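\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\pmod #1{\ ({\rm mod}\ #1)}
\def\le{\leqslant}
\def\ge{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[Quadratic equations in four primes]{Diagonal quadratic equations in four prime variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Building on the method of Green and Peluse, we prove the local-global principle for prime solutions of $a_1p_1^2+\cdots+a_4p_4^2=N$, for all $N$ when the form is indefinite and for all large $N$ when it is positive definite. The principle fails in three variables. We also show that every large $N\equiv4\pmod{24}$ is a sum of four squares of primes, with two of the primes at most $N^{13/32+\varepsilon}$.
\end{abstract}

\maketitle

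\section{Introduction}

Hua \cite{Hua} showed in 1938 that five squares of primes suffice to represent every large integer in the class $5$ modulo $24$. The corresponding conjecture for four squares and the class $4$ modulo $24$ was long approached through weaker problems. Br\"udern and Fouvry \cite{BF} replaced the primes by almost primes. Liu, Liu and Zhan \cite{LLZ} kept the primes and added a bounded number of powers of $2$. This number was brought down to $46$ by Zhao \cite{Zhao} and to $31$ by Hathi \cite{Ha}. In December 2026, Green and Peluse \cite{GP} gave a proof of the conjecture itself. They report a related simultaneous proof by Ding, Li, Liu, Sun and Zhao, and a related idea occurs in the work of Sun \cite{Sun} on two primes and two almost primes.

For integer variables, the step from Lagrange's form to arbitrary coefficients was taken by Kloosterman \cite{K}. The corresponding equation in primes is
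\begin{equation}\label{diag}
a_1p_1^2+a_2p_2^2+a_3p_3^2+a_4p_4^2=N.
\end{equation}
Its analogue in five primes was treated by Liu and Tsang \cite{LT}, and generic forms in seven primes have recently been treated by Pei \cite{Pei}. The case $p_1^2+p_2^2-p_3^2-p_4^2=h\ne0$ of \eqref{diag} controls the minor arcs in the problem with powers of $2$, and Zhao \cite{Zhao} remarks on its difficulty even when one variable is unrestricted.

Call \eqref{diag} \emph{locally soluble} if it has a solution in $p$-adic units for every prime $p$. Our first result shows that this condition is sufficient.

\begin{thm}\label{t1}
There is an absolute constant $C$ with the following property. Let $a_1,\ldots,a_4$ be nonzero integers, let $A=\max(3,|a_1|,\ldots,|a_4|)$, and let $N$ be an integer for which \eqref{diag} is locally soluble.

{\rm(i)} If all $a_j$ are positive and $N\ge\exp((\log A)^C)$, then \eqref{diag} has a solution in primes.

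{\rm(ii)} If the $a_j$ are not all of one sign, then the prime solutions are Zariski dense in the quadric \eqref{diag}. When $N\ne0$, one of them satisfies $\max p_j\le2|N|^{1/2}+\exp((\log A)^C)$.
\end{thm}

For example, $p_1^2+p_2^2-p_3^2-p_4^2=h$ has infinitely many solutions whenever $24\mid h$. Part (ii) is a statement of the type conjectured by Bourgain, Gamburd and Sarnak \cite{BGS}, and local solubility is plainly necessary for it. The number of variables in Theorem \ref{t1} cannot be reduced: we show in Section 5 that
\begin{equation}\label{tern}
16p_1^2+16p_2^2+p_3^2=9^{2j+1}
\end{equation}
is locally soluble for every $j\ge0$, but never soluble in primes.

Our second result strengthens the theorem of \cite{GP}.

\begin{thm}\label{t2}
Let $\varepsilon>0$. Every sufficiently large $N\equiv4\pmod{24}$ can be written as $p_1^2+p_2^2+p_3^2+p_4^2$ with primes $p_j$ satisfying $p_3,p_4\le N^{13/32+\varepsilon}$.
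\end{thm}

Apart from the case $N=0$, both theorems come from one result on the forms
\begin{equation}\label{split}
F(x)=f_1(x_1,x_2)+f_2(x_3,x_4).
\end{equation}
Here $f_1,f_2$ are integral binary quadratic forms, definite or not, with discriminants $\Delta_1,\Delta_2$. We always assume that
$$E:=2\Delta_1\Delta_2f_1(1,0)f_1(0,1)f_2(1,0)f_2(0,1)\ne0 .$$

\begin{thm}\label{t3}
Let $0<\varepsilon<1/100$. There is $\delta=\delta(\varepsilon)>0$ such that the following holds for $X\ge X_0(\varepsilon)$. Let $X^{13/16+\varepsilon}\le Y\le X$ and $R_0=\exp((\log X)^\delta)$. Suppose that the coefficients of $F$ are at most $R_0$ in absolute value. Let $N\ne0$ and $1\le Q\le R_0$ be integers, let $r\in\Z^4$, and assume that

{\rm(a)} $F(y)=N$ for some $y\in[X/R_0,X]^2\times[Y/R_0,Y]^2$;

{\rm(b)} for every prime $p$ there is $\xi_p\in(\Z_p^\times)^4$ with $F(\xi_p)=N$ and $\xi_p\equiv r\pmod{Q\Z_p}$.

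Then $F(p_1,\ldots,p_4)=N$ has at least $Y^{2-\varepsilon}$ solutions in primes with $p_j\equiv r_j\pmod Q$ and $|p_j-y_j|\le y_j/R_0$.
\end{thm}

The basic mechanism is that of Green and Peluse. They make $p_1^2+p_2^2$ and $p_3^2+p_4^2$ divisible by numbers with many prime factors, average over the Gaussian integers having these norms, and control the average by the Gowers $U^3$ norm. We add three things. First, we replace the Gaussian primes by explicit integral similitudes of $f_1$ and $f_2$. These require no information on class groups or split primes, which gives the uniformity in the coefficients. Second, we confine the mean square to a thin neighbourhood of the conic $f_1=N$, where the short interval theorem of Ter\"av\"ainen \cite{T} applies. Together with Kloosterman's method in an unbalanced box, this lets $Y$ be smaller than $X$ by a power. Third, when $N=0$ the two multipliers cannot be coprime to $N$, and the Kloosterman sums degenerate. We then construct a multiplier common to both binary forms, and apply the sieve to a parametrization of the cone.

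As in \cite{GP}, the solutions found are special ones. We do not obtain an asymptotic formula, nor do we treat quaternary forms that are not of the shape \eqref{split}.

\section{Preliminary results}

Fix $0<\varepsilon<1/100$, let $X$ be large, and put $L=\log X$. We write $|\cdot|$ for the maximum norm, $\tau$ for the divisor function, and $e(t)=e^{2\pi it}$. Let $\vartheta(n)=\log n$ if $n$ is prime and $\vartheta(n)=0$ otherwise. For a real function $g$ and an interval $I$ of integers, put
$$\|g\|_{U^3(I)}=\frac{\|g1_I\|}{\|1_I\|},\qquad\text{where}\quad \|g\|^8=\sum_{n\in\Z,\,h\in\Z^3}\ \prod_{\omega\in\{0,1\}^3}g(n+\omega\cdot h).$$

Let $\Lambda_w(n)=\prod_{p\le w}(1-1/p)^{-1}$ if $n$ has no prime factor $p\le w$, and let $\Lambda_w(n)=0$ otherwise. An \emph{exceptional zero of level $w$} is a real zero $\beta\ge1-c_0/\log w$ of $L(s,\chi)$, where $\chi$ is real and primitive of conductor at most $w$, and $c_0$ is a small absolute constant. There is at most one such pair $(\beta,\chi)$, by \cite[Corollary 11.10]{MV}. Put $\widetilde\Lambda_w(n)=\Lambda_w(n)(1-\chi(n)n^{\beta-1})$ if the pair exists, and $\widetilde\Lambda_w=\Lambda_w$ otherwise.

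\begin{lemma}[{\cite[Theorem 1.1]{T}}]\label{ter}
There is $c=c(\varepsilon)>0$ such that, for $2\le x^{5/8+\varepsilon}\le H\le x$ and $2\le w\le\exp((\log x)^{1/10})$, the von Mangoldt function satisfies
$$\|\Lambda-\widetilde\Lambda_w\|_{U^3(x,x+H]}\ll_\varepsilon w^{-1/32}+\exp(-(\log x)^c).$$
\end{lemma}

We take $\delta=\min(c,1/10)/20$. The next lemma makes the argument independent of whether exceptional zeros exist.

\begin{lemma}\label{model}
There is $R\in\{\exp(L^\delta),\exp(L^{4\delta})\}$ for which, with $w=\exp((\log R)^4)$ and $\Lambda^\sharp=\widetilde\Lambda_w$, the following hold. If $n\ge X^{1/2}$, then $0\le\Lambda^\sharp(n)\le L$, and $\Lambda^\sharp(n)\ge1/R$ when $n$ has no prime factor $p\le w$. If $X^{1/2}\le x\le2X$ and $x^{5/8+\varepsilon}\le H\le x$, then
\begin{equation}\label{unif}
\|\vartheta-\Lambda^\sharp\|_{U^3(x,x+H]}\ll w^{-1/32}.
\end{equation}
\end{lemma}

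\begin{proof}
Put $R_j=\exp(L^{4^j\delta})$. Suppose first that there is an exceptional zero of level $R_2$ with conductor greater than $R_1$. Take $R=R_0$, so that $w=R_1$. An exceptional zero $\beta$ of level $R_1$ belongs to a different character. Hence $1-\beta>c_0/\log R_2$ by uniqueness, and $n^{\beta-1}\le1/2$.

Otherwise take $R=R_1$, so that $w=R_2$. An exceptional zero of level $w$ now has conductor $q\le R$. Since $1-\beta\gg q^{-1/2}(\log q)^{-2}$ by \cite[Corollary 11.12]{MV}, we have $1-n^{\beta-1}\ge1/R$. This proves the lower bound, and the upper bound follows from Mertens' theorem.

Finally, $\|g\|_{U^3(I)}^8\ll\|g\|_\infty^7|I|^{-1}\sum_I|g|$, so the proper prime powers contribute $O(Lx^{-1/64})$ to the norm. Thus \eqref{unif} follows from Lemma \ref{ter}.
\end{proof}

From now on $R$, $w$ and $\Lambda^\sharp$ are as in this lemma, and $D=\exp((\log R)^3)$. In the list
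$$L,\quad R,\quad D,\quad w,\quad\exp(\sqrt L),\quad X,$$
each term exceeds any fixed power of its predecessor. The exponents in expressions $R^{O(1)}$ will be absolute.

We need a standard generalized von Neumann inequality (compare \cite[Section 2]{GP}).

\begin{lemma}\label{gvn}
Let $B,h\ge2$ be integers. Let $\ell_1,\ldots,\ell_4$ be pairwise independent linear forms on $\Z^2$ with integer coefficients of size at most $B$, and let $\psi_1,\ldots,\psi_4:\Z\to\R$ satisfy $|\psi_2|,|\psi_3|,|\psi_4|\le1$. Then, with $I=[-2Bh,2Bh]$,
$$\sum_{t\in[1,h]^2}\prod_{j=1}^4\psi_j(\ell_j(t))\ll B^4h^2(\log Bh)^2\|\psi_1\|_{U^3(I)}.$$
\end{lemma}

\begin{proof}
Choose a prime $P\in[100B^2h,200B^2h]$ and regard each $\psi_j1_I$ as a function modulo $P$. The forms remain pairwise independent modulo $P$. The indicator of $[1,h]^2$ has Fourier coefficients of total mass $O(\log^2P)$, and each character can be absorbed into $\psi_2$ and $\psi_3$. In the resulting complete average, translate $t$ along the kernels of $\ell_2,\ell_3,\ell_4$ and apply Cauchy's inequality three times. This bounds the average by the $U^3(\Z/P\Z)$ norm of $\psi_11_I$, which is $O(\|\psi_1\|_{U^3(I)})$.
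\end{proof}

We use the fundamental lemma of the sieve \cite[Chapter 6]{FI} in the following form.

\begin{lemma}\label{sieve}
There are absolute constants $s,c_1>0$ with the following property. Let $Z\ge2$, let $\mathcal P$ be a set of primes up to $Z$, and let $\kappa$ be multiplicative with $0\le\kappa(p)\le\min(4/5,10/p)$. Suppose that, in a finite sequence of integers with nonnegative weights, the multiples of $l$ have weight $\kappa(l)V+O(\mathcal E)$ for every squarefree $l\le Z^s$ composed of primes in $\mathcal P$. Then the terms with no prime factor in $\mathcal P$ have weight at least $c_1V(\log Z)^{-10}-O(Z^s\mathcal E)$.
\end{lemma}

\begin{lemma}\label{div}
Let $f=ax^2+bxy+cy^2$ have discriminant $\Delta$ and integer coefficients of size at most $R$, with $a\Delta\ne0$. If $m\ne0$, then $f(z)=m$ has $O(R^2\tau(|m|))$ solutions $z\in\Z^2$ with $|z|\le X^2$.
\end{lemma}

\begin{proof}
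We have $(2az_1+bz_2)^2-\Delta z_2^2=4am$. If $\Delta$ is a square, the left side factorizes. If not, there are at most $\tau(|4am|)$ ideals of norm $|4am|$ in $\Q(\sqrt\Delta)$, and each has $O(L)$ generators whose conjugates are at most $X^3$ in size.
\end{proof}

\section{A mean value estimate}

In this section and the next we treat two cases together. Let $W$ be the product of the primes dividing $20!\,EQ$, and put $X_1=X$, $X_2=Y$.

\emph{Case I.} The hypotheses of Theorem \ref{t3} hold. They remain true with $R$ in place of $R_0$.

\emph{Case II.} We have $N=0$, $Q=1$, $Y=X$ and $y=X\xi/|\xi|$. Here $\xi\in\Z^4$ is a primitive zero of $F$ whose coordinates are positive and coprime to $W$, and $f_1(\xi_1,\xi_2)\ne0$. In this case implied constants may depend on $F$ and $\xi$, and $X$ is large in terms of them.

Let $C_0$ be an absolute constant, to be chosen in Section 5, and let $K=2^k$ be the least power of $2$ with $K\ge R^{C_0}$.

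\begin{lemma}\label{mult}
For $i=1,2$ there are a positive integer $d_i$ and a set $\mathcal S_i$ of $K$ integral $2\times2$ matrices with the following properties.

{\rm(i)} Each $\gamma\in\mathcal S_i$ satisfies $\det\gamma=d_i$ and $f_i(\gamma z)=d_if_i(z)$. Its entries are at most $D$ in size, and $Qd_1d_2\le D$.

{\rm(ii)} The four rows of two distinct members of $\mathcal S_i$ are pairwise independent.

{\rm(iii)} If $p\mid d_i$, then $p>L^2$ and $p\nmid W$. Moreover, the image modulo $p$ of each $\gamma\in\mathcal S_i$ is a line other than the coordinate axes.

{\rm(iv)} In Case I, the numbers $d_1,d_2,N$ are pairwise coprime. In Case II, we have $d_1=d_2$, and each $\gamma$ is congruent modulo $W$ to an invertible scalar and satisfies $\gamma=\sqrt{d_1}\,(1+O(R^{-3/2}))$.
\end{lemma}

\begin{proof}
To a form $f=ax^2+bxy+cy^2$ of discriminant $\Delta$ we attach the matrix
$$J=\begin{pmatrix}-b&-2c\\2a&b\end{pmatrix}.$$
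We identify scalars with scalar matrices. A direct calculation gives $J^2=\Delta$ and
\begin{equation}\label{sim}
\det(u+vJ)=u^2-\Delta v^2,\qquad f((u+vJ)z)=(u^2-\Delta v^2)f(z).
\end{equation}
Take $f=f_i$. Suppose that the numbers $n_j=u_j^2-\Delta v_j^2$ $(1\le j\le k)$ exceed $1$, are pairwise coprime, and satisfy $(n_j,Wv_j)=1$. Let $\mathcal S_i$ consist of the products $\prod_j(u_j\pm v_jJ)$, and let $d_i=\prod_jn_j$.

If $p\mid n_j$, then $v_jJ$ has the distinct eigenvalues $\pm u_j$ modulo $p$. Neither eigenline is a coordinate axis, because $p\nmid2ac$. The other factors of a product are invertible modulo $p$ and commute with $J$. So the image of the product modulo $p$ is the eigenline determined by its $j$th sign.

Let $\gamma,\gamma'$ be two products whose $j$th signs differ. We may write $\gamma'\gamma^{-1}=u+vJ$ with $u,v\in\Q$. If a row of $\gamma'$ is proportional to a row of $\gamma$, then an entry of $u+vJ$ vanishes. Hence $\gamma'=\lambda M\gamma$ with $\lambda\in\Q$ and $M\in\{1,J+b,J-b\}$. Now $\det M\in\{1,4ac\}$ and $\lambda^2\det M=1$. Thus, for $p\mid n_j$, the matrix $\lambda M$ is invertible modulo $p$ and preserves both eigenlines. This is impossible, since $\gamma$ and $\gamma'$ have different images. So the $K$ products are distinct and (ii) holds.

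It remains to choose $u_j$ and $v_j$. Let $P$ be a monic integer polynomial of degree at most $4$ with no fixed prime divisor, and let $0<|n|\le X^3$. By Lemma \ref{sieve}, there are $\gg R^2(\log L)^{-10}$ integers $t\in(R^2,2R^2]$ for which $P(t)$ has no prime factor up to $L^2$. For only $O(R^2/L)$ of them is $P(t)$ divisible by a larger prime factor of $n$. We may therefore choose $2k$ such values $P(t)$ in succession, changing $P$ if we wish, each coprime to $W$, to the earlier values, and in Case I to $N$.

In Case I we use $P(t)=t^2-\Delta_i$ and $(u,v)=(t,1)$, taking $k$ values for each $i$.

In Case II choose $m_1,m_2\in\{W,2W\}$ so that the numbers $\lambda_i=m_i^2\Delta_i$ are distinct, and use
$$P(t)=t^4-2(\lambda_1+\lambda_2)t^2+(\lambda_1-\lambda_2)^2 .$$
Since $P(t)\equiv t^4\pmod W$ and $6\mid W$, there is no fixed prime divisor. For both $i=1$ and $i=2$ we have
$$P(t)=u^2-\Delta_iv^2,\qquad\text{where}\quad u=t^2+\lambda_i-\lambda_{3-i},\quad v=2m_it.$$
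We use the same $k$ values of $t$ for both forms. A prime dividing $P(t)$ and $t$ would divide $\lambda_1-\lambda_2$ and exceed $L^2$, so $(P(t),v)=1$. Also $u\pm vJ\equiv t^2\pmod W$ and $u\pm vJ=\sqrt{P(t)}\,(1+O(R^{-2}))$. This gives (iv).

In both cases $d_i$ and all entries are of size at most $R^{O(k)}=\exp(O((\log R)^2))$, which gives (i).
\end{proof}

Put $d=\mathrm{lcm}(d_1,d_2)$. Fix a smooth $\omega:\R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Define
$$\omega_j(t)=\omega\Big(\frac{R(t-y_j)}{y_j}\Big),\qquad\Omega(x)=\prod_{j=1}^4\omega_j(x_j),\qquad\phi_j(t)=\omega_j(t)1_{t\equiv r_j\pmod Q}.$$
Our counting function is
\begin{equation}\label{defT}
T(g_1,\ldots,g_4)=\frac1{K^2}\sum_{\gamma_1\in\mathcal S_1}\sum_{\gamma_2\in\mathcal S_2}\ \sum_{\substack{x\in\gamma_1\Z^2\times\gamma_2\Z^2\\F(x)=N}}\ \prod_{j=1}^4\phi_j(x_j)g_j(x_j).
\end{equation}

\begin{lemma}\label{mean}
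Suppose that one of $g_1,\ldots,g_4$ is $\vartheta-\Lambda^\sharp$, and each of the others is $\vartheta$ or $\Lambda^\sharp$. Then
$$|T(g_1,\ldots,g_4)|\le K^{-1/2}R^{C_1}Y^2/d,$$
where $C_1$ is an absolute constant independent of $C_0$.
\end{lemma}

\begin{proof}
For $z\in\Z^2$ put $n_1(z)=d_1f_1(z)$, $n_2(z)=N-d_2f_2(z)$ and
$$\Phi_i(z)=\frac1K\sum_{\gamma\in\mathcal S_i}(\phi_{2i-1}g_{2i-1})((\gamma z)_1)\,(\phi_{2i}g_{2i})((\gamma z)_2).$$
Then $\Phi_i\ll L^2$, and $\Phi_i$ is supported in $|z|\le4DX_i$. We have
\begin{equation}\label{Tsum}
T=\sum_{n_1(z)=n_2(z')}\Phi_1(z)\Phi_2(z').
\end{equation}
Let $H=12RY^2$. In a nonzero term the common value $n=n_1(z)=n_2(z')$ satisfies $|N-n|\le H$, and belongs to
$$\mathcal I=\{n:\ |N-n|\le2H,\ d_1\mid n,\ d_2\mid N-n\}.$$
Let $\rho_i(n)$ count the $z$ with $|z|\le5DX_i$ and $n_i(z)=n$.

The set $\mathcal I$ is a progression with difference $d$. In Case I, the quotients $n/d_1$ and $(N-n)/d_2$ run through reduced classes modulo $d_2$ and $d_1$ respectively. In Case II they run through consecutive integers. They lie in intervals of length at least $X^{3/2}$ inside $[-X^3,X^3]$. Shiu's theorem \cite{Sh} bounds the mean of $\tau^3$ over such a progression by $L^{O(1)}$. Hence Lemma \ref{div} gives
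\begin{equation}\label{cubes}
\sum_{n\in\mathcal I\setminus\{0,N\}}\rho_i(n)^3\le R^{O(1)}Y^2/d.
\end{equation}
Since $f_i$ has $O(DX)$ zeros in our range, we also have
\begin{equation}\label{first}
\sum_{n\in\mathcal I}\rho_i(n)\le R^{O(1)}Y^2/d.
\end{equation}
In Case I the terms of \eqref{Tsum} with $n\in\{0,N\}$ contribute at most $X^{1+o(1)}$, because only one of the two forms vanishes. In Case II there are no such terms, because $f_1\ne0$ on the support of $\Omega$.

Let $g_j=\vartheta-\Lambda^\sharp$ occur in $\Phi_i$. Let $\mathcal Z$ be the set of $z$ with $|z|\le4DX_i$, $n_i(z)\in\mathcal I$ and $|N-n_i(z)|\le H$. By Cauchy's inequality,
\begin{equation}\label{cs}
T\ll L^2\Big(\sum_{z\in\mathcal Z}\Phi_i(z)^2\Big)^{1/2}\Big(\sum_{n\in\mathcal I\setminus\{0,N\}}\rho_i(n)\rho_{3-i}(n)^2\Big)^{1/2}+X^{1+o(1)}.
\end{equation}
The second sum is at most $R^{O(1)}Y^2/d$, by \eqref{cubes}.

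Put $h=\lfloor X_i^{5/8+\varepsilon}\rfloor$. Partition $\Z^2$ into cells $\{z_0+Qdt:t\in[1,h]^2\}$, and let $\mathcal Z^*$ be the union of the cells that meet $\mathcal Z$. On each of these cells $n_i(z)$ is constant modulo $d$, and it varies by at most
$$D^4X_ih\le D^4X^{13/8+\varepsilon}\le Y^2\le H.$$
This is where the exponent $13/16$ enters. Thus every $z\in\mathcal Z^*$ satisfies $|z|\le5DX_i$ and $n_i(z)\in\mathcal I$. By \eqref{first}, we have $|\mathcal Z^*|\le R^{O(1)}Y^2/d$.

Extend the first sum in \eqref{cs} to $\mathcal Z^*$ and expand the square as an average over $\gamma,\gamma'\in\mathcal S_i$. The pairs with $\gamma=\gamma'$ contribute $O(L^4|\mathcal Z^*|/K)$.

Now fix $\gamma\ne\gamma'$ and a cell. By Lemma \ref{mult}(ii), the sum over the cell has the shape considered in Lemma \ref{gvn}, with $B=D^2$ and with translates of functions of size $O(L)$. Consider one of the factors $\phi_jg_j$. Its congruence condition is constant on the cell, and $\omega_j$ varies by $O(R^2Bh/X_i)=O(X^{-1/4})$. So we may replace $\phi_j$ in this factor by a constant, at a cost of $O(h^2X^{-1/5})$.

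If the factor does not vanish on the whole cell, then the relevant translate of $[-2Bh,2Bh]$ lies in $[X_i/(2R),2X_i]$, and \eqref{unif} applies to it. The sum over the cell is therefore
$$\ll h^2\big(D^9w^{-1/32}+X^{-1/5}\big)\ll h^2/K.$$
Hence $\sum_{\mathcal Z^*}\Phi_i^2\ll L^4|\mathcal Z^*|/K$, and the lemma follows from \eqref{cs}.
\end{proof}

\section{An application of the sieve}

We now bound $T^\sharp=T(\Lambda^\sharp,\Lambda^\sharp,\Lambda^\sharp,\Lambda^\sharp)$ from below. In Case I we first count integer solutions in our unbalanced box.

\begin{lemma}\label{count}
Suppose that we are in Case I. Let $M\le\exp(\sqrt L)$, and let $\mathcal C\subseteq\Z^4$ be defined by a congruence condition $\mathcal C_p$ modulo $p^{v_p(M)}$ at each prime $p$. Put
$$\sigma_p=\lim_{t\to\infty}p^{-3t}\#\{x\bmod p^t:\ x\in\mathcal C_p,\ F(x)\equiv N\pmod{p^t}\}.$$
Then
$$\sum_{x\in\mathcal C,\ F(x)=N}\Omega(x)=\mathfrak J\prod_p\sigma_p+O(X^{3/2+o(1)}),$$
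where $\mathfrak J$ is independent of $\mathcal C$ and satisfies $\mathfrak J\gg Y^2R^{-28}$.
\end{lemma}

\begin{proof}
Since $M=X^{o(1)}$, it suffices to treat a single class $b$ modulo $M$. Let
$$S(\alpha)=\sum_{x\equiv b\pmod M}\Omega(x)e(\alpha(F(x)-N)),\qquad S_v(q,\beta)=\sideset{}{^*}\sum_{a\bmod q}e\Big(\frac{v\bar a}q\Big)S\Big(\frac aq+\beta\Big).$$
We use the Farey dissection of order $P=\lfloor X\rfloor$. For fixed $q$ and $\beta$, the point $a/q+\beta$ lies on the arc about $a/q$ exactly when $\bar a$ lies in a certain interval modulo $q$. This interval is complete if $|\beta|\le1/(2qP)$ and empty if $|\beta|>1/(qP)$. Completing it gives Kloosterman's formula
\begin{equation}\label{farey}
\begin{split}
\int_0^1S(\alpha)\,d\alpha={}&\sum_{q\le P}\int_{|\beta|\le1/(2qP)}S_0(q,\beta)\,d\beta\\
&+O\Big(L\sum_{q\le P}\int_{1/2\le qP|\beta|\le1}\max_v|S_v(q,\beta)|\,d\beta\Big).
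\end{split}
\end{equation}
By Poisson summation, $S_v(q,\beta)=\sum_{m\in\Z^4}A_v(q,m)I(\beta,m/(qM))$, where
\begin{align*}
A_v(q,m)&=\frac{e(m\cdot b/(qM))}{(qM)^4}\sideset{}{^*}\sum_{a\bmod q}\ \sum_{t\bmod q}e\Big(\frac{a(F(b+Mt)-N)+m\cdot t+v\bar a}q\Big),\\
I(\beta,\zeta)&=\int_{\R^4}\Omega(x)e(\beta(F(x)-N)-\zeta\cdot x)\,dx.
\end{align*}

Write $q=q_0q_1$, where $q_1$ is the largest divisor of $q$ coprime to $ME$, and factor the double sum accordingly. Modulo $q_0$, Weyl differencing bounds the sum over $t$ by $q_0^2M^4|\Delta_1\Delta_2|^{1/2}$, and we sum over $a$ trivially. Modulo $q_1$ we complete the square. As there are four variables, the Gauss sum has modulus $q_1^2$ and does not depend on $a$. What remains is a Kloosterman sum, one of whose arguments is a unit multiple of $N$. Weil's bound gives, for any fixed $\eta>0$,
\begin{equation}\label{weil}
A_v(q,m)\ll(qX)^\eta q^{-3/2}\nu(q),\qquad\nu(q)=q_0^{1/2}(q_1,N)^{1/2}.
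\end{equation}
Since $N\ne0$, for every $U\ge1$ we have
\begin{equation}\label{nu}
\sum_{q\le U}\nu(q)\le U\tau(|N|)\prod_{p\mid ME}(1-p^{-1/2})^{-1}\ll UX^\eta.
\end{equation}

Up to the factor $e(-\beta N)$, the integral $I$ is a product $I_1I_2$ of integrals over $\R^2$. On expanding $|I_i|^2$ with variables $x$ and $x+h$, and integrating by parts in $x$, we obtain
$$|I_i|^2\ll X_i^2\int_{\R^2}\big(1+|\beta\nabla f_i(h)|X_iR^{-2}\big)^{-3}dh\ll R^4\beta^{-2}.$$
Hence $I_i\ll R^2\min(X_i^2,|\beta|^{-1})$. Repeated integration by parts also shows that we may discard all $m$ except those whose $i$th pair of coordinates has size at most $X^\eta q(|\beta|X_i+X_i^{-1})$ for $i=1,2$. For $q\le P$ and $|\beta|\le1/(qP)$, summation over these pairs gives
$$\sum|I_1|\ll X^{3\eta}\min(X^2,|\beta|^{-1}),\qquad\sum|I_2|\ll X^{3\eta}\big(q^2+\min(Y^2,|\beta|^{-1})\big).$$

A nonzero $m$ survives only if $|\beta|\ge X^{-2\eta}/(qX)$ or $q\ge X^{-2\eta}Y$. The first of these inequalities also holds in the error term of \eqref{farey}. Either of them implies $\sum|I_2|\ll X^{7\eta}qX$. By \eqref{weil} and \eqref{nu}, the error term of \eqref{farey} and the terms with $m\ne0$ together contribute
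$$\ll X^{1+O(\eta)}\sum_{q\le P}q^{-1/2}\nu(q)\ll X^{3/2+O(\eta)}.$$
In the term $m=0$ we may extend the integral to all $\beta$ with the same error, since $I\ll R^4\beta^{-2}$. The resulting integral $\mathfrak J=\int_\R I(\beta,0)\,d\beta$ is $O(Y^2X^\eta)$. So, again with the same error, we may extend the sum to all $q$. The series $\sum_qA_0(q,0)$ converges absolutely, and its Euler product is $\prod_p\sigma_p$.

By Fourier inversion, $\mathfrak J$ is the integral of $\Omega$ over the real quadric with respect to the measure $dx/dF$. Since $|\Delta_1|\ge1$, we have $|\nabla f_1(y_1,y_2)|\gg X/R^2$; say $|\partial_1F(y)|\gg X/R^2$. On the box
$$|x_1-y_1|\le XR^{-4},\qquad|x_2-y_2|\le XR^{-9},\qquad|x_3-y_3|,|x_4-y_4|\le YR^{-9},$$
we have $\Omega=1$ and $X/R^2\ll|\partial_1F|\ll RX$. Moving the last three variables changes $F$ by $O(X^2R^{-8})$. So for each choice of them the box contains a root $x_1$. Therefore $\mathfrak J\gg XY^2R^{-27}/(RX)$.
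\end{proof}

\begin{lemma}\label{low1}
In Case I we have $T^\sharp\ge R^{-C_2}Y^2/d$, where $C_2$ is an absolute constant independent of $C_0$.
\end{lemma}

\begin{proof}
Fix $\gamma_1$ and $\gamma_2$. We bound the inner sum in \eqref{defT} from below, distinguishing three kinds of primes.

For $p\mid W$, put $e_p=v_p(Q\Delta_1)+1$ and require $x\equiv\xi_p\pmod{p^{e_p}}$. Some partial derivative of $F$ at $\xi_p$ has valuation at most $v_p(\Delta_1)<e_p$. If the other three coordinates agree with those of $\xi_p$ modulo $p^{2e_p}$, then Hensel's lemma supplies a solution in the required class. Hence $\sigma_p\ge p^{-6e_p}$, and $\prod_{p\mid W}\sigma_p\ge R^{-O(1)}$.

For $p\mid d_1$, require that $(x_1,x_2)\in\gamma_1\Z_p^2$ and $p\nmid x_1x_2x_3x_4$. By Lemma \ref{mult}(iii), the admissible $(x_1,x_2)$ have measure $p^{-v_p(d_1)}(1-1/p)$, and they satisfy $p\mid f_1(x_1,x_2)$. Since $p\nmid EN$, the congruence $f_2(x_3,x_4)\equiv N\pmod p$ has at least $p-1$ solutions. All are nonsingular, and at most four have a zero coordinate. Thus $\sigma_p\ge p^{-v_p(d_1)}(1-6/p)$. We treat $p\mid d_2$ in the same way. There are at most $L$ of these primes, each greater than $L^2$, so $\prod_{p\mid d}\sigma_p\ge1/(2d)$.

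For $p\nmid Wd$ we impose no condition. With $\chi=(\frac{\Delta_1\Delta_2}p)$, the number of nonzero solutions modulo $p$ is $p^3-\chi p$ if $p\nmid N$, and $p^3+\chi(p^2-p)-1$ if $p\mid N$. These solutions are nonsingular. The class $x\equiv0\pmod p$ contributes only when $p^2\mid N$, and then it contributes $p^{-2}$ times the density for $N/p^2$. By induction on $v_p(N)$ we get $\sigma_p\le2$. Also $\sigma_p\ge1-p^{-2}$ if $p\nmid N$, and $\sigma_p\ge1-1/p$ if $p\mid N$. Altogether,
$$V:=\mathfrak J\prod_p\sigma_p\ge R^{-O(1)}Y^2/d.$$

For $p\nmid Wd$, let $\kappa(p)\sigma_p$ be the density under the extra condition $p\mid x_1x_2x_3x_4$. At most $8p^2$ solutions modulo $p$ satisfy it. Hence $\kappa(p)\sigma_p\le8/p+2/p^2$, and $\kappa(p)\le10/p<1/2$.

We apply Lemma \ref{sieve} to the products $x_1x_2x_3x_4$, with weights $\Omega(x)$, with $Z=w$, and with the primes $p\le w$ not dividing $Wd$. By Lemma \ref{count} we may take $\mathcal E=X^{3/2+o(1)}$. As $Y^2\ge X^{13/8}$, the sifted solutions have weight at least $R^{-O(1)}Y^2/d$. They lie in $\gamma_1\Z^2\times\gamma_2\Z^2$ and are congruent to $r$ modulo $Q$. Their coordinates have no prime factor $p\le w$, so $\prod_j\Lambda^\sharp(x_j)\ge R^{-4}$. Since $\Lambda^\sharp\ge0$, the lemma follows.
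\end{proof}

\begin{lemma}\label{low2}
The conclusion of Lemma \ref{low1} also holds in Case II.
\end{lemma}

\begin{proof}
Over the principal ideal domain $\Z[1/W]$ the form $F$ is unimodular, so the primitive zero $\xi$ lies in a hyperbolic plane that splits off. Thus $\Z[1/W]^4$ has a basis $\xi,\xi',\zeta_1,\zeta_2$ in which
$$F(s\xi+t\xi'+v_1\zeta_1+v_2\zeta_2)=\mu st+f_0(v_1,v_2),$$
where $\mu$ and the discriminant $\Delta_0$ of $f_0$ are units. After multiplying by a power of $W$, we may assume that $\xi',\zeta_1,\zeta_2\in W\Z^4$. Then $\mu$ and $f_0$ are integral, and $W\mid\Delta_0$.

Let $J_0$ be the matrix attached to $f_0$. For $u,v\in\Z^2$ put $n(u)=u_1^2-\Delta_0u_2^2$ and $v'=(u_1+u_2J_0)v$, and define
$$\Xi(u,v)=n(u)\xi-\mu f_0(v)\xi'+\mu(v_1'\zeta_1+v_2'\zeta_2).$$
By \eqref{sim} we have $F(\Xi)=0$. Fix $\gamma_1,\gamma_2$, and let $x(u,v)=(\gamma_1\oplus\gamma_2)\Xi(u,v)$. Since $d_1=d_2=d$, this too is a zero of $F$.

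Let $\kappa(p)$ be the proportion of $(u,v)$ modulo $p$ for which $p\mid x_1x_2x_3x_4$. We have $\Xi\equiv u_1^2\xi\pmod W$, so Lemma \ref{mult}(iv) gives $\kappa(p)=1/p$ for $p\mid W$. For $p\nmid W$, the polynomials $n(u),f_0(v),v_1',v_2'$ are linearly independent modulo $p$. By Lemma \ref{mult}(iii), no row of $\gamma_1$ or $\gamma_2$ vanishes modulo $p$. Hence each $x_j(u,v)$ is a nonzero quadratic polynomial modulo $p$, and $\kappa(p)\le8/p$.

Define $U>0$ by $U^2=X/(|\xi|\sqrt d)$, and consider the cube
$$0\le u_1-U,\ u_2,\ v_1,\ v_2\le UR^{-2}.$$
On it $\Xi=U^2(\xi+O(R^{-2}))$, so $x=y+O(XR^{-3/2})$ and $\Omega(x)=1$. We apply Lemma \ref{sieve} with $Z=w$, $V=U^4R^{-8}$ and $\mathcal E=U^3w^{O(1)}$. It shows that, for at least $U^4R^{-9}$ integer points of the cube, no $x_j$ has a prime factor $p\le w$.

The vector $x$ determines $n(u)$ and $v'$, while $u$ and $v'$ determine $v$. By Lemma \ref{div}, the number of pairs of points of the cube giving the same $x$ is
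$$\ll U^2\sum_{1\le n\le2U^2}R^4\tau(n)^2\ll U^4R^5 .$$
By Cauchy's inequality, the sifted points give $\gg U^4R^{-23}\gg R^{-23}X^2/d$ distinct vectors $x$. Each has weight at least $R^{-4}$ in \eqref{defT}.
\end{proof}

\section{Proofs of the theorems}

Take $C_0=2(C_1+C_2+1)$. Replacing $\vartheta$ by $\Lambda^\sharp$ in one variable at a time, we write $T(\vartheta,\vartheta,\vartheta,\vartheta)-T^\sharp$ as a sum of four terms covered by Lemma \ref{mean}. With Lemmas \ref{low1} and \ref{low2}, this gives in both cases
$$T(\vartheta,\vartheta,\vartheta,\vartheta)\ge(1-4/R)R^{-C_2}Y^2/d.$$
A prime solution has weight $O(L^4)$ in \eqref{defT}. Therefore
\begin{equation}\label{final}
\#\{(p_j):\ F(p_1,\ldots,p_4)=N,\ p_j\equiv r_j\pmod Q,\ |p_j-y_j|\le y_j/R\}\ge\frac{Y^2}{D^2}.
\end{equation}
In Case I this proves Theorem \ref{t3}.

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose first that $N\ne0$. We use Theorem \ref{t3} with $\varepsilon=1/200$ and $Y=X$. If $C$ is large enough, then $X\ge\exp(\frac12(\log A)^C)$ implies $X\ge X_0$ and $R_0\ge3A$. For (i), take $Q=1$, $X=N^{1/2}$ and $y_j=X/(2\sqrt{a_j})$.

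For (ii), we may suppose that $a_1>0>a_2$. Let $X\ge2|N|^{1/2}+\exp((\log A)^C)$, and define positive $y_j$ by
$$|a_3|y_3^2=|a_4|y_4^2=\frac{X^2}8,\qquad a_1y_1^2=\frac{X^2}2+N,\qquad|a_2|y_2^2=\frac{X^2}2+a_3y_3^2+a_4y_4^2 .$$
Then $F(y)=N$ and $X^2/(8A)\le y_j^2\le3X^2/4$. Taking $Q=1$, we obtain a prime solution with $\max p_j\le X$.

By increasing $X$, we may also take $Q$ to be any power of $2$. So the prime solutions approximate every solution in $2$-adic units. These solutions form a nonempty open set of $\Q_2$-points on a smooth, geometrically irreducible variety, and such a set is Zariski dense.

Now let $N=0$. By the Hasse--Minkowski theorem the projective quadric $F=0$ has a rational point, and so it satisfies weak approximation. Approximate a real zero with positive coordinates and $f_1\ne0$, together with a unit zero at each $p\mid W$. This shows that the directions of the vectors $\xi$ allowed in Case II are dense among the directions of positive real zeros. By \eqref{final}, there are prime zeros tending to infinity with each of these limiting directions.

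If a polynomial vanishes at all prime zeros, its homogeneous part of highest degree therefore vanishes on an open part of the real cone, and so is divisible by $F$. Induction on the degree shows that $F$ divides the polynomial itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We may suppose that $\varepsilon<1/100$. The condition $N\equiv4\pmod{24}$ gives solutions in $2$-adic and $3$-adic units. For $p\ge5$, the Cauchy--Davenport theorem shows that every residue is a sum of four nonzero squares, and these solutions lift to $\Z_p$. Apply Theorem \ref{t3} with $Q=1$, $X=N^{1/2}$, $Y=X^{13/16+\varepsilon}$, $y_3=y_4=Y$ and $y_1=y_2=(N/2-Y^2)^{1/2}$.
\end{proof}

Finally, we verify the assertion about \eqref{tern}. Put $m=3^{2j+1}$. There are unit solutions modulo $8$, $3$ and $5$ by inspection, and modulo every $p\ge7$ by the Cauchy--Davenport theorem. Hence the equation is locally soluble.

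Suppose that it has a prime solution. Then $p_3$ is odd. If $p_3=3$, then $p_1=p_2=3$ and $m^2=297$, which is absurd. So $m-p_3$ and $m+p_3$ are positive and have greatest common divisor $2$. Their product is $(4p_1)^2+(4p_2)^2$, so each is a sum of two squares. One of them is therefore $2$ modulo $8$, and the other is divisible by $8$. Adding them gives $m\equiv1\pmod4$, a contradiction. This is an instance of the exceptional behaviour of ternary forms on square classes, known from the work of Jones and Pall \cite{JP}.

\end{document}
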